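\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label={\upshape(\arabic*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\hd}{top}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tH}{\widetilde{H}}
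\newcommand{\KK}{\mathsf{K}}
\newcommand{\TT}{\mathsf{T}}

\begin{document}
\title{Rouquier's conjecture for principal $2$-blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C20, 16E35, 18G80}
\keywords{Rouquier's conjecture, hyperfocal subgroups, splendid Rickard equivalences, Clifford theory, bricks}

\begin{abstract}
Let $N$ be a normal subgroup of a finite group $G$, and suppose that $N$ has an abelian Sylow $2$-subgroup $Q$. We prove that the principal $2$-blocks of $G$ and $N_G(Q)$ are splendidly Rickard equivalent, whatever the index of $N$ is. The main step carries two-term tilts, taken along orbits of bricks, across extensions of even degree. As an application, Rouquier's conjecture on blocks with abelian hyperfocal subgroups holds for all principal $2$-blocks.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A central problem in modular representation theory is Brou\'e's abelian defect group conjecture \cite{Br}, which Rickard \cite{Ric} strengthened by asking for a splendid equivalence. For principal $2$-blocks it is a theorem, resting on work of Rickard, Rouquier, Okuyama, Gollan--Okuyama and Marcus.

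\begin{theorem}[{see \cite[Sections 4 and 6]{CR}}]\label{thm:broue}
Let $k$ be an algebraically closed field of characteristic $2$ and $G$ a finite group with an abelian Sylow $2$-subgroup $P$. Then the principal blocks $B_0(kG)$ and $B_0(kN_G(P))$ are splendidly Rickard equivalent.
\end{theorem}

The conclusion can fail for nonabelian $P$, as $\Sym_4$ shows. Rouquier \cite[A.2]{Rou} proposed an extension in which $P$ is replaced by Puig's hyperfocal subgroup \cite{P}. For the principal $p$-block, this is the Sylow $p$-subgroup $Q=P\cap O^p(G)$ of $O^p(G)$. \emph{Rouquier's conjecture} then predicts that $B_0(kG)$ and $B_0(kN_G(Q))$ are splendidly Rickard equivalent whenever $Q$ is abelian.

Much of the evidence with $P$ nonabelian concerns characters. Holloway, Koshitani and Kunugi \cite{HKK} treated defect groups with a cyclic subgroup of index $p$. Horimoto and Watanabe \cite{HW} gave a perfect isometry for principal blocks with $Q$ cyclic, and recorded the case of abelian $Q$ as a problem. Recently Hu, Zhang and Zhou \cite{HZZ} studied hyperfocal subalgebras for a class of blocks which includes those with $Q$ cyclic or Klein four; their introduction surveys further results. At the prime $2$ a cyclic hyperfocal subgroup is trivial, and the principal blocks with dihedral Sylow subgroups are described in \cite{KL}. To our knowledge, the conjecture has remained open for principal $2$-blocks in general, even as a statement about derived categories.

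In view of Theorem \ref{thm:broue}, the difficulty is to pass from $O^2(G)$ to $G$. The usual methods for extending Rickard equivalences \cite{M1,M2} average over the quotient group, so they need the index to be odd. On the other hand, Kozakai and Sakai \cite{KS} showed that Clifford theory remains effective when the index is a power of the characteristic. A brick then restricts to a semibrick whose members form one orbit, and a two-term simple-minded collection restricts to a two-term simple-minded collection. Thus a two-term tilt over the larger group can only move whole orbits of bricks over the smaller one.

Our construction is in line with this principle. We tilt along one orbit of bricks at a time. The superfluous terms created by each tilt are controlled by multiplicity-free orbit sums. Such sums are bricks for the larger group, so the terms split off without averaging. This deals with field automorphisms of even order.

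\begin{theorem}[see Theorem \ref{thm:sl2}]\label{thm:intro1}
Let $n\geq 2$. There is a splendid Rickard equivalence between the principal $2$-blocks of $\SL_2(2^n)$ and of its Borel subgroup which, together with its defining homotopy equivalences, is equivariant for the full group of field automorphisms.
\end{theorem}

A second difficulty comes from permutations of even order of the simple factors. We overcome it with a simplicial tensor power, and obtain a result with no hypothesis on the quotient group.

\begin{theorem}[see Theorem \ref{thm:main}]
Let $k$ be an algebraically closed field of characteristic $2$, $G$ a finite group, and $N$ a normal subgroup with an abelian Sylow $2$-subgroup $Q$. Then $B_0(kG)$ and $B_0(kN_G(Q))$ are splendidly Rickard equivalent. The same holds over a complete discrete valuation ring of characteristic $0$ with residue field $k$.
\end{theorem}

\begin{corollary}[see Corollary \ref{cor:rouquier}]
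Rouquier's conjecture holds for the principal $2$-block of every finite group.
\end{corollary}

If the automorphisms are forgotten, the sequence of tilts behind Theorem \ref{thm:intro1} is Okuyama's \cite{Oku}; see \cite{HLZ} for a published account and \cite{M2} for automorphisms of order prime to the characteristic. What is new is equivariance in even order, and we give a self-contained proof. The passage to simple groups follows the plan of Marcus \cite{M1}. We use Theorem \ref{thm:broue} only for $J_1$ and the Ree groups. We make no claim about non-principal blocks or odd primes.

\medskip
\noindent
{\bf Organization.}
Section \ref{sec:pre} contains background material. Section \ref{sec:sl2} treats $\SL_2(2^n)$, and Section \ref{sec:main} deduces the general case. The Appendix constructs the tensor powers needed for wreath products.

\medskip
\noindent
{\bf Conventions and notation.}
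From now on $k$ is algebraically closed of characteristic $2$, and $\OO$ is a complete discrete valuation ring of characteristic $0$ with residue field $k$. Groups are finite, modules are finitely generated, and complexes are bounded. We write $\otimes=\otimes_k$, $V^*=\Hom_k(V,k)$, and $\simeq$ for homotopy equivalence. A $kG$-$kG'$-bimodule is a $k[G\times G']$-module via $(g,g')v=gvg'^{-1}$. For a group $R$ we put $\delta(R)=\{(x,x)\mid x\in R\}$.

\section{Preliminaries}\label{sec:pre}

\subsection{Equivariant Rickard complexes}

Let $A$ and $A'$ be sums of blocks of $kG$ and $kG'$. A complex $C$ of $A$-$A'$-bimodules, projective on each side, is a \emph{Rickard complex} if $C\otimes_{A'}C^*\simeq A$ and $C^*\otimes_AC\simeq A'$. When $G$ and $G'$ have a common Sylow $2$-subgroup $P$, it is \emph{splendid} if its terms are direct summands of permutation modules whose point stabilizers are conjugate to subgroups of $\delta(P)$.

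\begin{definition}
Let $S\trianglelefteq G$ and $S'\trianglelefteq G'$, with a fixed identification $G/S=G'/S'$. An \emph{equivariant} $kS$-$kS'$-bimodule is a module for the group
\[
\Delta=\{(g,g')\in G\times G'\mid gS=g'S'\}.
\]
Duals and tensor products of equivariant bimodules are equivariant. An \emph{equivariant Rickard complex} is a Rickard complex of equivariant bimodules for which the differentials, the two homotopy equivalences and their homotopies are all equivariant.
\end{definition}

If $G=S\rtimes\Gamma$ and $G'=S'\rtimes\Gamma$, then an equivariant bimodule is a bimodule with a compatible action of $\Gamma$. The following dictionary holds for any index.

\begin{proposition}[{\cite[Section 2]{M1}}]\label{prop:marcus}
The functor $\Ind_\Delta^{G\times G'}$ is an equivalence from equivariant $kS$-$kS'$-bimodules to $G/S$-graded $kG$-$kG'$-bimodules. Its inverse takes the component of degree $1$, and it commutes with tensor products and duals. In particular, if $b$ and $b'$ are the principal block idempotents of $kS$ and $kS'$, then equivariant Rickard complexes for $kSb$ and $kS'b'$ correspond to graded Rickard complexes for $kGb$ and $kG'b'$.
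\end{proposition}

The next lemma is the equivariant form of a standard argument (compare \cite[Section 2]{Ric}).

\begin{lemma}\label{lem:oneside}
Put $A=B_0(kS)$ and $A'=B_0(kS')$. Let $C$ be an equivariant complex of $A$-$A'$-bimodules, projective on each side. If the unit $A'\to C^*\otimes_AC$ is an equivariant homotopy equivalence, then $C$ is an equivariant Rickard complex.
\end{lemma}
\begin{proof}
The standard symmetrizing forms are invariant under group automorphisms. Hence $C\otimes_{A'}-$ and $C^*\otimes_A-$ are biadjoint on the equivariant homotopy categories. Let $Z$ be the cone of the counit $C\otimes_{A'}C^*\to A$. A triangle identity gives $C^*\otimes_AZ\simeq0$. By the other adjunction, every morphism $Z\to C\otimes_{A'}C^*[1]$ is zero, so $A\simeq (C\otimes_{A'}C^*)\oplus Z$. The endomorphism ring of $A$ is local, and $Z\not\simeq A$ since $C^*\not\simeq0$. Therefore $Z\simeq0$.
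\end{proof}

We mainly use the following situation. Let $S\trianglelefteq G$, let $Q$ be a Sylow $2$-subgroup of $S$, and put $H=N_S(Q)$ and $\tH=N_G(Q)$. Then $G/S=\tH/H$. The group $\Delta\leq G\times\tH$ acts transitively on the set $S$ by $(g,h)s=gsh^{-1}$, with point stabilizer $\delta(\tH)$.

\begin{definition}
A $k\Delta$-module is \emph{diagonal} if it is a direct summand of $k\Omega$ for a finite $\Delta$-set $\Omega$ which admits a $\Delta$-map $\Omega\to S$.
\end{definition}

A diagonal module is projective over $kS$ and over $kH$. Since $\tH$ has odd index in $G$, an equivariant Rickard complex with diagonal terms induces a splendid Rickard complex for $G$ and $\tH$.

\subsection{Orbits of bricks}

A module over a finite dimensional $k$-algebra $\Lambda$ is a \emph{brick} if its endomorphism ring is $k$. A \emph{semibrick} is a set of bricks with no nonzero homomorphisms between distinct members. We use the following elementary converse to Clifford's theorem for bricks \cite{KS} in place of Maschke's theorem.

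\begin{lemma}\label{lem:clifford}
Let a group $\Gamma$ act on $\Lambda$, and let $\mathcal S$ be a finite $\Gamma$-stable semibrick with orbits $\mathcal S_1,\ldots,\mathcal S_r$. Suppose that $V_i$ is a $\Lambda\rtimes\Gamma$-module whose restriction is $\bigoplus_{X\in\mathcal S_i}X$. Then $\{V_1,\ldots,V_r\}$ is a semibrick. Consequently, homomorphisms between direct sums of the $V_i$ are given by scalar matrices, and the injective ones and the surjective ones split.
\end{lemma}
\begin{proof}
We have $\Hom_\Lambda(V_i,V_j)=0$ for $i\neq j$. A $\Lambda$-endomorphism of $V_i$ is a family of scalars indexed by $\mathcal S_i$, and it commutes with $\Gamma$ exactly when this family is constant.
\end{proof}

\subsection{Groups with abelian Sylow $2$-subgroups}

\begin{theorem}[{\cite{W,Bom}}]\label{thm:walter}
Let $N$ have abelian Sylow $2$-subgroups and $O_{2'}(N)=1$. Then $O^{2'}(N)$ is the direct product of an abelian $2$-group and of simple groups from the following list:
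\begin{enumerate}
\item $\SL_2(2^n)$ with $n\geq2$,
\item $\PSL_2(r)$ with $r\equiv\pm3\pmod 8$ and $r>5$,
\item $J_1$, and ${}^2G_2(3^{2j+1})$ with $j\geq1$.
\end{enumerate}
\end{theorem}

We recall the automorphisms of a group $S$ in this list. The group $\Aut(S)/S$ is abelian, and $\Aut(S)=G_0\rtimes\Phi$ with $\Phi$ cyclic of odd order, as follows. In case (1), $G_0=\Aut(S)$ is the extension of $S$ by its field automorphisms and $\Phi=1$. In case (2), $G_0=\PGL_2(r)$, and in case (3), $G_0=S$. In these two cases $\Phi$ is the group of field automorphisms, which is trivial for $J_1$. For a suitable Sylow $2$-subgroup $Q$ of $S$ we have
\begin{equation}\label{eq:aut}
N_{\Aut(S)}(Q)=N_{G_0}(Q)\times\Phi,\qquad C_{G_0}(Q)=Q.
\end{equation}
Indeed, in case (2) the group $N_{G_0}(Q)$ is a copy of $\Sym_4$ defined over the prime field, and for the Ree groups it is a subgroup $2^3{:}7{:}3$ of ${}^2G_2(3)$.

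\section{Tilting along orbits of bricks}\label{sec:sl2}

In this section $q=2^n$ with $n\geq 2$ and $S=\SL_2(q)$. Let $H=Q\rtimes T$ be the subgroup of upper triangular matrices, where $T$ consists of the diagonal ones. We put $B=kH$, which is a block. Equivariance refers to the group $\Gamma$ of field automorphisms. Our aim is the following.

\begin{theorem}\label{thm:sl2}
There is an equivariant Rickard complex of $B_0(kS)$-$B$-bimodules with diagonal terms.
\end{theorem}

We begin by describing $B$. Fix an embedding $\F_q\subseteq k$. Put $\Xi=\Z/(q-1)$, identified with $\{0,\ldots,q-2\}$. For $\mu\in\Xi$, let $k_\mu$ be the simple $B$-module on which $\mathrm{diag}(t,t^{-1})$ acts as $t^\mu$, and let $e_\mu\in kT$ be the corresponding idempotent. Elements of $e_\mu V$ are said to have \emph{weight} $\mu$. Let $u(c)\in Q$ be the matrix with upper right entry $c$, and set
\[
x_i=\sum_{c\in\F_q^\times}c^{-2^i}u(c)\qquad(i\in\Z/n).
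\]
These elements lie in $\rad kQ$. Modulo $\rad^2kQ$ they form the basis dual to the functionals $u(c)\mapsto c^{2^j}$. Thus $kQ=k[x_0,\ldots,x_{n-1}]/(x_0^2,\ldots,x_{n-1}^2)$.

For an integer $0\leq a\leq q-1$ with binary digits $a_i$, put $x^{(a)}=\prod_ix_i^{a_i}$. Then $Be_\mu$ has the basis $x^{(a)}e_\mu$, and $x^{(a)}e_\mu$ has weight $\mu+2a$. These weights are distinct, except that $a=0$ and $a=q-1$ both give $\mu$. The inverse $\gamma$ of the Frobenius automorphism generates $\Gamma$, and $\gamma(x_i)=x_{i+1}$ and $\gamma(e_\mu)=e_{2\mu}$. Since $\Gamma$ permutes the monomials and fixes $x^{(0)}$ and $x^{(q-1)}$, we obtain:
\begin{equation}\label{eq:trivial}
\text{an element of $\Gamma$ fixing $\mu$ and $\nu$ acts trivially on $e_\nu Be_\mu$.}
\end{equation}

Write $[\mu,\nu]=Be_\mu\otimes e_\nu B$. For a $\Gamma$-orbit $O$ in $\Xi\times\Xi$, the bimodule $P_O=\bigoplus_{(\mu,\nu)\in O}[\mu,\nu]$ is naturally equivariant. We denote by $\PP$ the class of equivariant bimodules isomorphic to direct sums of the $P_O$. Equivalently, these are the bimodules $\bigoplus Be_\mu\otimes V_{\mu\nu}\otimes e_\nu B$ in which $\Gamma$ permutes the spaces $V_{\mu\nu}$ and the stabilizer of $(\mu,\nu)$ acts trivially on $V_{\mu\nu}$. An object of $\PP$ is determined up to isomorphism by its underlying bimodule.

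\begin{lemma}\label{lem:split}
The following hold.
\begin{enumerate}
\item $\PP$ is closed under equivariant direct summands. Every injective or surjective equivariant homomorphism between objects of $\PP$ splits equivariantly.
\item Let $Z^{-1}\to B\oplus Z^0\to Z^1$ be an equivariant complex with $Z^i\in\PP$ and with cohomology only in degree $0$. Then it is equivariantly homotopy equivalent to $B\oplus Y$, where $Y\in\PP$ and $Y\oplus Z^{-1}\oplus Z^1\cong Z^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Lemma \ref{lem:clifford} applies to the tops of the bimodules $P_O$. Hence each $P_O$ is equivariantly indecomposable, and the first claim follows from the Krull--Schmidt theorem. Equivariant maps between tops of objects of $\PP$ are scalar matrices, so they lift equivariantly.

Let $\varphi$ be an injective or surjective map in $\PP$. Projective $B$-bimodules are injective, so $\varphi$ splits as a bimodule map. It therefore induces an injective, respectively surjective, map on tops. By Lemma \ref{lem:clifford} this map has an equivariant one-sided inverse. A lift of this inverse, composed with $\varphi$, is an automorphism by Nakayama's lemma.

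(2) The bimodule $B$ is indecomposable and not projective. So every map $Z^{-1}\to B$ vanishes on the socle, and every map $B\to Z^1$ lands in the radical. It follows that the component $Z^{-1}\to Z^0$ is injective. By (1) we can remove a contractible equivariant summand and obtain a complex $B\oplus Z'\to Z^1$ with $Z^0\cong Z^{-1}\oplus Z'$. Now the component $Z'\to Z^1$ is surjective, and we apply (1) once more.
\end{proof}

We call $U\subseteq\Xi\setminus\{0\}$ \emph{admissible} if $-U=U$ and $2U=U$. If $U\neq\emptyset$, let $I(U)$ be the $\Gamma$-orbit of its largest element. For a $\Gamma$-stable set $J\subseteq\Xi$ and for $\lambda\neq0$, put
\[
Y_J=\bigoplus_{\mu\in J}[-\mu,\mu]\in\PP,\qquad y_\lambda=x^{(\lambda)}e_{-\lambda}\in e_\lambda Be_{-\lambda}.
\]
Note that $\gamma(y_\lambda)=y_{2\lambda}$, and that $\lambda\neq-\lambda$ because $q-1$ is odd.

\begin{lemma}\label{lem:digits}
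Let $U\neq\emptyset$ be admissible, $\lambda\in I(U)$ and $\nu\in U$. Then $y_\lambda x^{(a)}e_\nu\neq0$ if and only if $(\nu,a)$ is $(-\lambda,0)$ or $(\lambda,q-1-\lambda)$.
\end{lemma}
\begin{proof}
The product is nonzero in the two stated cases. For the converse, we may apply an element of $\Gamma$ and assume that $\lambda=\max U$. If the product is nonzero, then $\nu+2a\equiv-\lambda\pmod{q-1}$ and $a':=q-1-\lambda-a\geq0$. The positive integers $\lambda+2a$ and $\lambda+2a'$ are congruent to $-\nu$ and $\nu$, and their sum is $2(q-1)$. So the smaller of them belongs to $U$. The maximality of $\lambda$ forces $a=0$ or $a'=0$.
\end{proof}

The next lemma produces the orbit of bricks along which we tilt. The \emph{Fitting idempotent} of an element $z$ of a finite dimensional algebra is the unique idempotent $f\in zk[z]$ such that $z-zf$ is nilpotent. Its formation commutes with algebra homomorphisms.

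\begin{lemma}\label{lem:bricks}
Let $U\neq\emptyset$ be admissible and $I=I(U)$. Let $B\to A$ be a homomorphism to a symmetric algebra such that $A\cong B\oplus Y_U$ as $B$-bimodules. Let $w_\mu\in A$ correspond to $e_{-\mu}\otimes e_\mu$ for $\mu\in U$, and put $M_\mu=A\otimes_Bk_\mu$ for $\mu\in\Xi$. For $\lambda\in I$, let $f_\lambda\in e_\lambda Ae_\lambda$ be the Fitting idempotent of $y_\lambda w_\lambda$. Then the following hold for $\lambda,\lambda'\in I$.
\begin{enumerate}
\item $Af_\lambda\cong Be_\lambda\oplus Be_{-\lambda}$ as $B$-modules.
\item The map $Af_\lambda\to M_\lambda$, $z\mapsto z\otimes1$, is surjective. Its kernel $K_\lambda$ is isomorphic to $\rad Be_\lambda$ as a $B$-module.
\item $\{K_\lambda\mid\lambda\in I\}$ is a semibrick. The dimension of $f_{\lambda'}Af_\lambda$ is $2$ if $\lambda'=\lambda$, is $1$ if $\lambda'=-\lambda$, and is $0$ otherwise.
\end{enumerate}
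\end{lemma}
\begin{proof}
First we find the simple $A$-modules. Both algebras are symmetric and $A$ is projective over $B$, so $A\otimes_B-$ is left and right adjoint to restriction.

If $\mu\notin U$, then $M_\mu$ restricts to $k_\mu$, and we put $L_\mu=M_\mu$. If $\mu\in U$, then $M_\mu$ restricts to $k_\mu\oplus Be_{-\mu}$. Its $B$-socle is $k_\mu\oplus k_{-\mu}$, and the copy $1\otimes k_\mu$ of $k_\mu$ generates $M_\mu$. Hence every nonzero proper submodule has $B$-socle $k_{-\mu}$. If $M_\mu$ were simple, the nonzero map $M_{-\mu}\to M_\mu$ would be an isomorphism by dimension, but the two restrictions are not isomorphic. So $\soc M_\mu$ is a simple module $L_{-\mu}$ with $B$-socle $k_{-\mu}$.

By adjunction every simple $A$-module embeds in some $M_\mu$. Thus the $L_\mu$ for $\mu\in\Xi$ are all the simple modules, and $\soc_BL_\mu=k_\mu$. The two adjunctions now give
\[
\hd_A M_\mu=L_\mu\quad(\mu\in\Xi),\qquad \hd_BL_\mu=k_{-\mu}\quad(\mu\in U).
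\]
In particular, the $B$-module $L_\lambda$ is the image of a nonzero map $Be_{-\lambda}\to Be_\lambda$, so it is isomorphic to $Bx^{(q-1-\lambda)}e_\lambda$. Its weight spaces have dimension at most one, and $y_\lambda$ maps $e_{-\lambda}L_\lambda$ isomorphically onto $e_\lambda L_\lambda\neq0$.

The rank of $y_\lambda$ on an $A$-module is at least the sum of its ranks on the composition factors. By Lemma \ref{lem:digits}, its rank on $M_\mu$ is $1$ for $\mu=\pm\lambda$ and $0$ otherwise. Since $L_\lambda$ is the top of $M_\lambda$ and the socle of $M_{-\lambda}$, we obtain
\begin{equation}\label{eq:mult}
[M_\mu:L_\lambda]=\begin{cases}1&(\mu=\pm\lambda),\\0&(\text{otherwise}).\end{cases}
\end{equation}
The same count shows that $y_\lambda$ annihilates every simple module other than $L_\lambda$.

Next we identify $f_\lambda$. The action on $L_\lambda$ gives a surjective homomorphism of $B$-bimodules
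\[
A\to\Hom_k(\soc_BL_\lambda,\hd_BL_\lambda),
\]
whose target is the top of $[-\lambda,\lambda]$. It vanishes on the summand $B$ and on $[-\mu,\mu]$ for $\mu\neq\lambda$, so it does not vanish on $w_\lambda$. Hence $y_\lambda w_\lambda$ acts as a nonzero scalar on the line $e_\lambda L_\lambda$. Thus $f_\lambda$ acts on $L_\lambda$ as the projection onto this line and annihilates the other simple modules. So $Af_\lambda$ is a projective cover of $L_\lambda$.

(1) The $B$-module $Af_\lambda$ is projective. The multiplicity of $Be_\mu$ in it is
\[
\dim\Hom_B(Af_\lambda,k_\mu)=\dim\Hom_A(Af_\lambda,M_\mu)=[M_\mu:L_\lambda],
\]
so the claim follows from \eqref{eq:mult}.

(2) The image of $1\otimes1$ in $\hd_A M_\lambda$ spans $e_\lambda L_\lambda$, so $f_\lambda\otimes1$ generates $M_\lambda$. Over $B$, the module $K_\lambda$ is the kernel of a surjection $Be_\lambda\oplus Be_{-\lambda}\to k_\lambda\oplus Be_{-\lambda}$. Schanuel's lemma gives the claim.

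(3) By (2) and Lemma \ref{lem:digits}, the rank of $y_{\lambda'}$ on $K_\lambda$ is $1$ if $\lambda'=\lambda$ and $0$ otherwise. Moreover $\soc K_\lambda=\soc Af_\lambda=L_\lambda$. So $[K_\lambda:L_{\lambda'}]$ is $1$ if $\lambda'=\lambda$ and $0$ otherwise, and the $K_\lambda$ form a semibrick. Finally, $\dim f_{\lambda'}Af_\lambda=[K_\lambda:L_{\lambda'}]+[M_\lambda:L_{\lambda'}]$.
\end{proof}

For a complex $C$ of $kS$-$B$-bimodules, we write $kS$-linear maps on the right. Then the right action of $B$ is an algebra homomorphism to $\Hom^\bullet_{kS}(C,C)$. If the terms of $C$ are projective over $kS$, this complex is $C^*\otimes_{kS}C$, and the homomorphism is the unit.

\begin{definition}
Let $U$ be admissible. An equivariant complex $C$ of $B_0(kS)$-$B$-bimodules \emph{has type $U$} if its terms are diagonal and $\Hom^\bullet_{kS}(C,C)$ is equivariantly homotopy equivalent to the bimodule $B\oplus Y_U$.
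\end{definition}

\begin{proposition}\label{prop:step}
Let $U\neq\emptyset$ be admissible and $I=I(U)$. If there is a complex $C$ of type $U$, then there is a complex $C'$ of type $U\setminus(I\cup-I)$.
\end{proposition}
\begin{proof}
Put $E=\Hom^\bullet_{kS}(C,C)$ and $A=H^0(E)$. For complexes $V,V'$ of projective $kS$-modules there is a natural duality
\begin{equation}\label{eq:dual}
\Hom_{K^b(kS)}(V,V')\cong\Hom_{K^b(kS)}(V',V)^*.
\end{equation}
So $A$ is symmetric, and Lemma \ref{lem:bricks} applies to it.

\emph{Step 1: the construction.} An equivariant homotopy equivalence $B\oplus Y_U\to E$ provides chain endomorphisms $w_\mu=e_{-\mu}w_\mu e_\mu$ of $C$ with $\gamma(w_\mu)=w_{2\mu}$. For $\lambda\in I$, let $f_\lambda$ be the Fitting idempotent of $y_\lambda w_\lambda$ in the algebra of chain endomorphisms of $C$. Then $\gamma(f_\lambda)=f_{2\lambda}$, and the image of $f_\lambda$ in $A$ is the idempotent of Lemma \ref{lem:bricks}. We define equivariant complexes
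\[
D=\bigoplus_{\lambda\in I}Cf_\lambda\otimes e_\lambda B,\qquad C'=\operatorname{cone}(\partial\colon D\to C),
\]
where $\partial$ sends $c\otimes z$ to $cz$.

The complex $D$ is an equivariant direct summand of $C\otimes B$, where $H$ acts on the right factor only. If $\phi\colon\Omega\to S$ is a $\Delta$-map, then so is $\Omega\times H\to S$, $(\omega,h)\mapsto\phi(\omega)h$. Hence $C'$ has diagonal terms.

\emph{Step 2: reduction to three terms.} Let $E'=\Hom^\bullet_{kS}(C',C')$. It has an equivariant, degreewise split filtration with factors
\[
\Hom^\bullet(D,C)[-1],\qquad \Hom^\bullet(C,C)\oplus\Hom^\bullet(D,D),\qquad \Hom^\bullet(C,D)[1].
\]
The Hom complexes involving $D$ are equivariant summands of $B^*\otimes E$, $B^*\otimes E\otimes B$ and $E\otimes B$. So each is equivariantly homotopy equivalent to its $H^0$. We identify $B^*$ with $B$ by the standard form. It follows that $E'$ is equivariantly homotopy equivalent to a complex
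\begin{equation}\label{eq:three}
Z^{-1}\longrightarrow A\oplus Z\longrightarrow Z^1,
\end{equation}
whose first differential is induced by composition with $\partial$ on the two sides, and where
\[
Z^{-1}=\bigoplus_{\lambda\in I}Af_\lambda\otimes e_\lambda B,\quad
Z=\bigoplus_{\lambda,\lambda'\in I}Be_{\lambda'}\otimes f_{\lambda'}Af_\lambda\otimes e_\lambda B,\quad
Z^1=\bigoplus_{\lambda\in I}Be_\lambda\otimes f_\lambda A.
\]

\emph{Step 3: these three bimodules lie in $\PP$.} The bimodule $Z^{-1}$ is an equivariant summand of
\[
\bigoplus_{\lambda\in I}Ae_\lambda\otimes e_\lambda B\cong\bigoplus_{\lambda\in I}[\lambda,\lambda]\oplus\bigoplus_{\lambda\in I,\ \mu\in U}Be_{-\mu}\otimes e_\mu Be_\lambda\otimes e_\lambda B,
\]
which lies in $\PP$ by \eqref{eq:trivial}. So $Z^{-1}\in\PP$ by Lemma \ref{lem:split}, and likewise $Z^1\in\PP$. Put $Z_I=\bigoplus_{\lambda\in I}[\lambda,\lambda]$. Lemma \ref{lem:bricks} (1) and the isomorphism $f_\lambda A\cong(Af_\lambda)^*$ determine the underlying bimodules. Hence, equivariantly,
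\begin{equation}\label{eq:outer}
Z^{-1}\cong Z_I\oplus Y_I,\qquad Z^1\cong Z_I\oplus Y_{-I}.
\end{equation}

Applying $-\otimes_Bk_\lambda$ to the first isomorphism shows that $Af_\lambda\cong Be_\lambda\oplus Be_{-\lambda}$, compatibly with the stabilizer of $\lambda$. By \eqref{eq:trivial}, the stabilizer of $(\lambda',\lambda)$ acts trivially on $e_{\lambda'}Af_\lambda$, and so on its subspace $f_{\lambda'}Af_\lambda$. Thus $Z\in\PP$, and Lemma \ref{lem:bricks} (3) gives
\begin{equation}\label{eq:middle}
Z\cong Z_I\oplus Z_I\oplus Y_{I\cap-I}.
\end{equation}

\emph{Step 4: the cohomology.} Let $X$ be the two-term complex of $A$-$B$-bimodules
\[
\bigoplus_{\lambda\in I}Af_\lambda\otimes e_\lambda B\longrightarrow A
\]
in degrees $-1$ and $0$, given by multiplication. By \eqref{eq:three}, $H^{-1}(E')$ consists of the morphisms $C\to D$ in $K^b(kS)$ whose two composites with $\partial$ vanish. The functor $\Hom_{K^b(kS)}(C,-)$ is fully faithful on summands of sums of copies of $C$. Therefore
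\[
H^{-1}(E')\cong\Hom_{D^b(A)}(X,X[-1]).
\]

We argue by filtration, as in \cite[Section 2]{KS}. A composition series of $B$ filters $X=X\otimes_BB$ by the complexes $X_\mu=X\otimes_Bk_\mu$. So it suffices to show that $\Hom_{D^b(A)}(X_\mu,X_\lambda[-1])=0$ for all $\mu,\lambda\in\Xi$. By Lemma \ref{lem:bricks} (2), $X_\mu$ is isomorphic in $D^b(A)$ to $K_\mu[1]$ if $\mu\in I$ and to $M_\mu$ otherwise. For degree reasons only the case $\mu\notin I$, $\lambda\in I$ remains. There the space is
\[
\Hom_A(M_\mu,K_\lambda)=\Hom_B(k_\mu,\rad Be_\lambda)=0.
\]
Thus $H^{-1}(E')=0$, and $H^1(E')=0$ by \eqref{eq:dual}.

Now Lemma \ref{lem:split} (2) applies to \eqref{eq:three} with $Z^0=Y_U\oplus Z$. By \eqref{eq:outer} and \eqref{eq:middle}, it gives $E'\simeq B\oplus Y$ with $Y\oplus Y_I\oplus Y_{-I}\cong Y_U\oplus Y_{I\cap-I}$. Hence $Y\cong Y_{U\setminus(I\cup-I)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sl2}]
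Let $w\in S$ be the nontrivial permutation matrix. It is fixed by $\Gamma$ and satisfies $we_\mu=e_{-\mu}w$. The Bruhat decomposition gives an equivariant isomorphism $kS\cong B\oplus Y_\Xi$, in which $we_\mu$ generates $[-\mu,\mu]$.

The only non-principal block of $kS$ is $\mathrm{St}\otimes\mathrm{St}^*$, and the Steinberg module $\mathrm{St}$ restricts to $Be_0$. So this block is an equivariant summand with underlying bimodule $[0,0]$. By the Krull--Schmidt theorem, $B_0(kS)\cong B\oplus Y_{\Xi\setminus\{0\}}$ equivariantly. Thus the bimodule $B_0(kS)$ has type $\Xi\setminus\{0\}$.

Repeated use of Proposition \ref{prop:step} yields a complex $C$ of type $\emptyset$. Then $A=H^0(C^*\otimes_{kS}C)$ is isomorphic to $B$ as a bimodule. In particular it is a faithful $B$-module, so the algebra homomorphism $B\to A$ is injective, and hence bijective. Since $C^*\otimes_{kS}C\simeq A$ equivariantly, the unit is an equivariant homotopy equivalence. Lemma \ref{lem:oneside} completes the proof.
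\end{proof}

\begin{example}
Let $q=16$. The construction takes three steps, with the orbits
\[
\{7,11,13,14\},\qquad\{3,6,9,12\},\qquad\{5,10\}.
\]
Each brick in the last orbit has a stabilizer of order $2$ in $\Gamma\cong C_4$. We obtain a splendid Rickard equivalence between $B_0(k[\SL_2(16)\rtimes C_4])$ and $k[2^4{:}15{:}4]$. Here the Sylow $2$-subgroup is $C_2\wr C_4$, and the hyperfocal subgroup is elementary abelian of order $16$.
\end{example}

\section{Rouquier's conjecture for principal $2$-blocks}\label{sec:main}

We now apply Theorem \ref{thm:sl2} to arbitrary finite groups.

\begin{theorem}\label{thm:main}
Let $N$ be a normal subgroup of $G$ with an abelian Sylow $2$-subgroup $Q$. Then the principal blocks of $G$ and $N_G(Q)$ are splendidly Rickard equivalent, both over $k$ and over $\OO$.
\end{theorem}

For the proof we need a condition which keeps track of the principal block. Let $S$ be a direct product of simple groups from Theorem \ref{thm:walter}, with Sylow $2$-subgroup $Q$ and $H=N_S(Q)$. By \eqref{eq:aut}, $kH$ is a block. For $S\leq G\leq\Aut(S)$ and an equivariant complex $C$, the complex $k\otimes_{kS}C$ carries an action of $\Delta/(S\times1)\cong N_G(Q)$.

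\begin{definition}
A \emph{good complex} for $G$ is an equivariant Rickard complex $C$ of $B_0(kS)$-$kH$-bimodules with diagonal terms, such that all elements of odd order in $C_G(Q)$ act trivially on $k\otimes_{kS}C$.
\end{definition}

\begin{lemma}\label{lem:G0}
Let $S$ be a simple group from Theorem \ref{thm:walter}, and let $G_0$ be as in \eqref{eq:aut}. Then $G_0$ has a good complex.
\end{lemma}
\begin{proof}
The condition on elements of odd order is empty, as $C_{G_0}(Q)=Q$. So cases (1) and (3) follow from Theorems \ref{thm:sl2} and \ref{thm:broue}.

Let $S=\PSL_2(r)$ and $G_0=\PGL_2(r)$. Put $G_1=\PGL_2(3)=\Sym_4$ if $r\equiv3\pmod8$, and $G_1=\PGL_2(5)=\Sym_5$ if $r\equiv5\pmod8$. Let $S_1$ be the alternating subgroup of $G_1$. We identify $N_{G_0}(Q)$ with $\Sym_4\leq G_1$, and fix a Sylow $2$-subgroup $P\cong D_8$ of $\Sym_4$.

By \cite[Theorem 1.1]{KL}, there is a Morita equivalence between $B_0(kG_0)$ and $B_0(kG_1)$ given by an indecomposable bimodule $M$ with trivial source and vertex $\delta(P)$. The identification of Sylow subgroups used there preserves fusion, and hence preserves $Q$. Every automorphism of $P$ preserving $Q$ is inner, so we may assume that this identification is ours.

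The group $\Delta_1=(S\times S_1)\delta(P)$ has index $2$ in $G_0\times G_1$. By Green's indecomposability theorem, $M$ is induced from a direct summand $M_1$ of $k[\Delta_1/\delta(P)]$. So $M$ is graded, and its adjunction isomorphisms are graded. By Proposition \ref{prop:marcus}, $M_1$ is an equivariant Morita equivalence between $B_0(kS)$ and $B_0(kS_1)$. If $G_1=\Sym_4$, then $M_1$ is the required complex.

If $G_1=\Sym_5=\Aut(\SL_2(4))$, let $C$ be given by Theorem \ref{thm:sl2} for $q=4$. Then $M_1\otimes_{kS_1}C$ is an equivariant Rickard complex. Its terms are summands of permutation modules on $\Delta$-sets which map to $\Delta_1/\delta(P)$. It remains to show that the point stabilizers of $\Delta$ on $\Delta_1/\delta(P)$ are conjugate in $\Delta$ to subgroups of $\delta(\Sym_4)$.

Up to conjugation by $S\times1$, such a stabilizer is $\{(x,sxs^{-1})\mid x\in R\}$, where $R\leq P$, $s\in A_5$ and $sRs^{-1}\leq\Sym_4$. It suffices to find $h\in A_4$ which acts on $R$ in the same way as $s$. Put $j=s^{-1}(5)$. If $j=5$, take $h=s$. Otherwise the $2$-group $R$ fixes both $j$ and $5$, so it commutes with a transposition $\tau$ of the other three points. Then $h=s\tau(j\ 5)$ lies in $A_4$ and has the required action.
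\end{proof}

\begin{proposition}\label{prop:aut}
Let $S$ be a direct product of simple groups from Theorem \ref{thm:walter}. Then $\Aut(S)$ has a good complex.
\end{proposition}
\begin{proof}
Suppose first that $S$ is simple. Write $G=\Aut(S)=G_0\rtimes\Phi$, and let $C$ be a good complex for $G_0$. Let $b$ and $b'$ be the principal block idempotents of $kS$ and $k[S\Phi]$. The group $\Phi$ is cyclic of odd order and centralizes $Q$. By Alperin's theorem \cite{Al}, multiplication by $b'$ is an isomorphism $kSb\to k[S\Phi]b'$. As $S\Phi$ is normal in $G$, it is also an isomorphism $kG_0b\to kGb'$ of $G_0/S$-graded algebras.

Define $\pi(g)\in kG_0b$ for $g\in G$ by $\pi(g)b'=gb'$, and let $\bar g$ be the image of $g$ in $G/G_0=\Phi$. Then
\[
kGb\longrightarrow kG_0b\otimes k\Phi,\qquad gb\longmapsto\pi(g)\otimes\bar g
\]
is a homomorphism of crossed products for $G/S=G_0/S\times\Phi$. It is the identity in degree $1$, so it is an isomorphism. By \eqref{eq:aut} we also have $kN_G(Q)=kN_{G_0}(Q)\otimes k\Phi$. Hence $(\Ind C)\otimes k\Phi$ is a graded Rickard complex for $kGb$ and $kN_G(Q)$.

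By Proposition \ref{prop:marcus}, its component of degree $1$ is an equivariant Rickard complex for $G$. This component is $C$, with $(\varphi,\varphi)$ acting as left multiplication by $\pi(\varphi)\in kSb$ for $\varphi\in\Phi$. The element $\pi(\varphi)$ has augmentation $1$, so $\Phi$ acts trivially on $k\otimes_{kS}C$. The group $\Delta$ for $G_0$ has odd index in that for $G$. So each term is a summand of the module induced from its restriction, and is diagonal. Thus $C$ is good for $G$.

In general $S=\prod_iS_i^{m_i}$ with pairwise non-isomorphic simple groups $S_i$, and $\Aut(S)=\prod_i\Aut(S_i)\wr\Sym_{m_i}$. We apply Proposition \ref{prop:wreath} to a good complex for each $\Aut(S_i)$, and take the tensor product over $i$. This is an equivariant Rickard complex with diagonal terms. An element of $\Aut(S)$ centralizing $Q$ lies in the product of the base groups. So the condition on elements of odd order follows from the description of the terms in Proposition \ref{prop:wreath}.
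\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Splendid Rickard complexes lift from $k$ to $\OO$ by \cite[Theorem 5.2]{Ric}, so we work over $k$.

The normalizer of the image of $Q$ in $G/O_{2'}(N)$ is the image of $N_G(Q)$. Factoring out normal subgroups of odd order does not change principal blocks, and inflation along such quotients preserves splendid complexes. Hence we may assume that $O_{2'}(N)=1$.

By Theorem \ref{thm:walter}, $O^{2'}(N)=Q_0\times S$, where $Q_0$ is an abelian $2$-group and $S$ is a direct product of the listed simple groups. Both factors are normal in $G$. Put $Q_1=Q\cap S$. Then $Q=Q_0\times Q_1$, so $\tH:=N_G(Q_1)=N_G(Q)$.

Let $C$ be a good complex for $\Aut(S)$, given by Proposition \ref{prop:aut}. We restrict it along the conjugation homomorphism $G\to\Aut(S)$, which is the identity on $S$. This gives an equivariant Rickard complex with diagonal terms for $S\trianglelefteq G$. By Proposition \ref{prop:marcus},
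\[
\widetilde C=\Ind_\Delta^{G\times\tH}C
\]
is a splendid Rickard complex for $kGb$ and $k\tH$, where $b$ is the principal block idempotent of $kS$. It matches the blocks of these two algebras, and its block components are splendid Rickard complexes for the matched pairs.

The block matched with $B_0(kG)$ is the one containing the cohomology of $k\otimes_{kG}\widetilde C\cong k\otimes_{kS}C$, which is nonzero. By \eqref{eq:aut}, $C_{\Aut(S)}(Q_1)=Q_1\times\Psi$ with $\Psi$ of odd order. Since $C$ is good, $\tH$ acts on $k\otimes_{kS}C$ through its image in $N_{\Aut(S)}(Q_1)/\Psi$. This image contains $Q_1$ as a self-centralizing normal $2$-subgroup, so it has only one block. Modules inflated from the principal block of a quotient group lie in the principal block. Therefore $B_0(kG)$ is matched with $B_0(k\tH)$.
\end{proof}

\begin{corollary}\label{cor:rouquier}
If the principal $2$-block of $G$ has an abelian hyperfocal subgroup $Q$, then $B_0(\OO G)$ and $B_0(\OO N_G(Q))$ are splendidly Rickard equivalent. In particular, these blocks are derived equivalent and perfectly isometric.
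\end{corollary}
\begin{proof}
By \cite{P}, $Q$ is a Sylow $2$-subgroup of $O^2(G)$. So Theorem \ref{thm:main} applies with $N=O^2(G)$. For $\OO$ large enough, a derived equivalence induces a perfect isometry by \cite{Br}.
\end{proof}

\appendix
\section{Tensor powers of Rickard complexes}

The ordinary tensor power of a complex does not preserve homotopy equivalences once the symmetric group acts. For example, the tensor square of the contractible complex $k\xrightarrow{1}k$ is $k\to k\Sym_2\to k$, which is not contractible. We use instead the construction of Dold and Puppe \cite{DP} for non-additive functors.

Let $S\trianglelefteq G$, $Q$, $H$, $\tH$ and $\Delta$ be as in Section \ref{sec:pre}. For $S^m\trianglelefteq G\wr\Sym_m$, the corresponding groups are $Q^m$, $H^m$, $\tH\wr\Sym_m$ and $\Delta\wr\Sym_m$.

\begin{proposition}\label{prop:wreath}
Let $C$ be an equivariant Rickard complex of $B_0(kS)$-$B_0(kH)$-bimodules with diagonal terms, and let $m\geq1$. Then there is such a complex for $S^m\trianglelefteq G\wr\Sym_m$. Each of its terms is a direct summand of $V^{\otimes m}$ for some direct sum $V$ of terms of $C$.
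\end{proposition}
\begin{proof}
We use homological degrees. For a complex $X$ in nonnegative degrees, let $\KK(X)$ be the associated simplicial module under the Dold--Kan correspondence. Each $\KK(X)_j$ is a direct sum of terms of $X$. Let $\TT(X)$ be the normalized chain complex of the simplicial module
\[
j\longmapsto\KK(X)_j^{\otimes m},
\]
on which $\Sym_m$ acts by permuting the factors. If $X$ vanishes above degree $l$, then $\TT(X)$ vanishes above degree $ml$. Moreover $\TT(X)_j$ is a direct summand of $\KK(X)_j^{\otimes m}$.

Chain homotopies correspond to simplicial homotopies, and the latter are preserved by every functor applied degreewise. So $\TT$ preserves equivariant homotopy equivalences. The Eilenberg--Zilber equivalence and its homotopies are natural, and thus equivariant (see \cite[Sections 1--4]{DP} for these facts). Let $X$ be an equivariant complex of $kS$-$kH$-bimodules and $X'$ one of $kH$-$kS$-bimodules. Then $\KK(X)\otimes_{kH}\KK(X')$ is simplicially homotopy equivalent to $\KK(X\otimes_{kH}X')$. Taking $m$-th tensor powers and using Eilenberg--Zilber again, we obtain
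\begin{equation}\label{eq:EZ}
\TT(X)\otimes_{k[H^m]}\TT(X')\simeq\TT(X\otimes_{kH}X').
\end{equation}
The same holds with $S$ and $H$ interchanged.

After a shift, we may assume that $C$ lies in nonnegative degrees. Choose $d\geq1$ such that $C^*[d]$ does too, and put $\Sigma=\TT(k[d])$, a complex of $k\Sym_m$-modules. By \eqref{eq:EZ},
\begin{equation}\label{eq:inverse}
\begin{aligned}
\TT(C)\otimes_{k[H^m]}\TT(C^*[d])&\simeq B_0(kS)^{\otimes m}\otimes\Sigma,\\
\TT(C^*[d])\otimes_{k[S^m]}\TT(C)&\simeq B_0(kH)^{\otimes m}\otimes\Sigma.
\end{aligned}
\end{equation}

We claim that $\Sigma\otimes\Sigma^*\simeq k$. Let $\mathbb S$ be the standard $d$-simplex modulo its boundary. Then $\Sigma$ is the reduced normalized chain complex of the smash power $\mathbb S^{\wedge m}$, so its terms are permutation modules. For a $2$-subgroup $R$ of $\Sym_m$, the Brauer construction $\Sigma(R)$ is the reduced normalized chain complex of the fixed point set. This set is the sphere $\mathbb S^{\wedge o}$, where $o$ is the number of orbits of $R$ on $\{1,\ldots,m\}$. So $\Sigma(R)$ has one-dimensional total homology.

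On permutation modules the Brauer construction commutes with duals and tensor products. Hence the cone of the coevaluation $k\to\Sigma\otimes\Sigma^*$ has acyclic Brauer construction at every $R$, including $R=1$. A bounded complex of permutation modules with this property is contractible, by a theorem of Bouc \cite[Sections 6 and 7]{Bou}. This proves the claim.

By \eqref{eq:inverse} and the claim, tensoring with $\TT(C)$ is an equivalence of equivariant homotopy categories, with inverse given by $\TT(C^*[d])\otimes\Sigma^*$. So the unit of its adjunction with $\TT(C)^*$ is invertible, and $\TT(C)$ is an equivariant Rickard complex by Lemma \ref{lem:oneside}.

Finally, a $\Delta$-map $\Omega\to S$ gives a $\Delta\wr\Sym_m$-map $\Omega^m\to S^m$. Hence $V^{\otimes m}$ is diagonal whenever $V$ is, and the terms of $\TT(C)$ are diagonal.
\end{proof}

\end{document}
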